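\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\head}[1]{\subsection*{#1}}
\newcommand{\bz}{\mathbb Z}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\calt}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\CH}{CH}

\title{Equivariant hyperbolization of $3$-manifolds\\ with uniform injectivity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

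\begin{document}
\maketitle

\begin{abstract}
We show that every closed $3$-manifold with an action of a finite group $G$ is equivariantly invertibly homology cobordant, with twisted coefficients, to hyperbolic manifolds whose injectivity radius is bounded below by a universal constant, and is arbitrarily large outside a set of arbitrarily small relative volume. Their full isometry group is $G$. This sharpens a theorem of Auckly, Kim, Melvin and Ruberman. The case of the $3$-sphere already answers a question of Brock and Dunfield, and disproves a conjecture of Abert et al.\ on analytic torsion in uniformly discrete sequences. There are further applications to group actions on homology spheres and to equivariant corks.
\end{abstract}

\section{Introduction}

Gauge theory has revealed a great deal about homology cobordism of $3$-manifolds, and geometrization a great deal about the manifolds themselves, but the two kinds of information are hard to compare. One basic fact is that hyperbolicity alone does not restrict a homology cobordism class. This is a theorem of Myers \cite{My1}. Ruberman \cite{Rub} made the cobordisms invertible, and Auckly, Kim, Melvin and Ruberman \cite{AKMR} made them equivariant for any finite group action and allowed twisted coefficients. Closely related results, with control of isometry groups, come from Kawauchi's theory of imitations \cite{Kaw1,Kaw2}. In the other direction, Lin \cite{Lin} has studied the restrictions that geometric and spectral bounds place on homology cobordism classes.

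None of these constructions says how thick the hyperbolic manifold can be. This is delicate even if one prescribes only its homology. It is not known whether hyperbolic integer homology spheres can have arbitrarily large injectivity radius; this is the integral form of a question of Cooper (see \cite[\S1.2]{BD}). Brock and Dunfield \cite{BD} found homology spheres whose injectivity radius is large at \emph{most} points. Their construction loses control at the remaining points, and they asked whether a uniform lower bound could be imposed there as well.

In this paper we obtain both kinds of control at once, in every homology cobordism class and in the presence of any finite group action. The lower bound depends on neither the manifold nor the group.

Manifolds are smooth, compact and oriented unless the context indicates otherwise, and the given group actions are effective and preserve orientation. A cobordism $W$ from $M$ to $N$ is \emph{invertible} if $W\cup_N W'\cong M\times I$ for some cobordism $W'$. There is then a map $\pi_1(W)\to\pi_1(M)$, and $W$ is a \emph{$\bz[\pi_1(M)]$-homology cobordism} if both ends include by isomorphisms on homology with coefficients in $\bz[\pi_1(M)]$. The \emph{singular set} of an action consists of the points with nontrivial stabilizer. For a hyperbolic manifold $N$, write $\inj(N)$ for its least injectivity radius, and $N_{<R}$ for the set of points where the injectivity radius is less than $R$.

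\begin{thm}
There is a universal constant $\eps_0>0$ with the following property. Let a finite group $G$ act on a closed connected $3$-manifold $M$, and let $R,\delta>0$. Then $M$ is equivariantly invertibly $\bz[\pi_1(M)]$-homology cobordant to a hyperbolic manifold $N$, on which $G$ acts by isometries, such that
\begin{enumerate}
\item[\bf a)] $\inj(N)\ge\eps_0$,
\item[\bf b)] $\vol(N_{<R})<\delta\vol(N)$,
\item[\bf c)] $G$ is the full isometry group of $N$.
\end{enumerate}
The cobordism is a product near the singular set, deformation retracts to $M$, and has its own mirror image as an inverse.
\end{thm}

The main theorem of \cite{AKMR} is this statement without a), b), c) and the last two properties of the cobordism. The principal new content is a), and its compatibility with b).

A sequence $N_i$ \emph{Benjamini--Schramm converges} to $\HH$ if $\vol((N_i)_{<R})/\vol(N_i)\to0$ for every $R$. It is \emph{uniformly discrete} if $\inj(N_i)$ is bounded away from zero. Write $\tau(N)$ for the logarithm of the analytic torsion, normalized as in \cite{BD}, so that the corresponding $L^2$-invariant of $\HH$ is $1/6\pi$.

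\begin{cor}\label{C:spheres}
Every homology cobordism class of homology $3$-spheres contains a uniformly discrete sequence of hyperbolic manifolds $N_i$ that Benjamini--Schramm converges to $\HH$. These satisfy $\tau(N_i)/\vol(N_i)\to0$.
\end{cor}

This answers the question of Brock and Dunfield. It also disproves the conjecture of Abert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet that normalized analytic torsion converges to its $L^2$ counterpart along uniformly discrete sequences \cite[Conjecture 8.2 of the arXiv version]{ABB}. The examples in \cite{BD} had shown that the hypothesis of uniform discreteness could not simply be dropped.

The equivariant statement gives sharper forms of two applications in \cite{AKMR}. The proofs of all three corollaries are in \S6.

\begin{cor}\label{C:groups}
A finite group that acts on a homology $3$-sphere is the full isometry group of each term of a uniformly discrete sequence of hyperbolic homology spheres that Benjamini--Schramm converges to $\HH$. The new actions agree with the given one near the singular sets, and so are free if it is.
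\end{cor}

\begin{cor}\label{C:corks}
Suppose that the finite group $G$ acts on the boundary of a compact contractible $4$-dimensional submanifold of $\mathbb R^4$. For any $R$ and $\delta$, there is a $G$-cork whose boundary is hyperbolic and satisfies {\rm a), b)} and {\rm c)}.
\end{cor}

\begin{remark}
The strongest statement one could hope for would replace a) and b) by $\inj(N)\ge R$. For $M=S^3$ this would settle Cooper's question. We do not prove it: every manifold built here has a closed geodesic of universally bounded length. Our $\eps_0$ comes from compactness arguments and is not explicit.

Kent and Purcell \cite{KP} adapted \cite{BD} to knots in $S^3$, and Bader, Gelander and Sauer \cite{BGS} to sequences with very large torsion. Guo \cite{Guo} found cofinal towers of cusped manifolds with torsion-free homology. Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAG} built uniformly discrete sequences of homology spheres with a spectral gap, which prevents convergence to $\HH$.
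\end{remark}

Here is the plan of the proof. We cut most of $M$ into \emph{bricks}, one for each tetrahedron of a triangulation, and replace each brick by an acylindrical manifold from a fixed finite list. This follows the pattern of simplexwise hyperbolization \cite{DJ} and of the fake handles in \cite{AKMR}. Thurston's compactness theorem controls each brick in the resulting hyperbolic metric. If the edges of the triangulation have bounded degree, it follows that a presentation complex for $\pi_1(N)$ maps into the thick part of $N$, and this rules out short geodesics. Presentation complexes were compared with Margulis tubes in a related way by White \cite{Wh}.

To obtain b), we insert long \emph{necks}. As in \cite{BD}, a neck is made from a high power of a pseudo-Anosov map followed by its inverse, and it lies along a surface of large genus. The difficulty is that the known models for such regions have constants depending on the genus. We therefore take the necks to be covers of necks of one fixed genus, and shield them with many layers of bricks that are lifted in the same way. Contraction of the skinning map then forces the geometry of the neck in $N$ to be close to the lifted geometry. A second, asymmetric neck gives c).

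\section{Technical background}

\head{Simple manifolds}

Call a connected $3$-manifold \emph{simple} if its boundary is nonempty with all components of genus at least $2$, and it is irreducible and has no essential disks, annuli or tori. By Thurston's hyperbolization theorem \cite{Th1}, these are the manifolds that carry a hyperbolic metric with nonempty geodesic boundary. In particular their finite covers are simple. The fundamental group of a simple manifold contains a closed surface group with infinite index, so it embeds in no surface group.

\begin{lemma}[Myers]\label{L:glue}
Let $Y_0$ and $Y_1$ be disjoint unions of simple manifolds, glued along compact subsurfaces $F_i\subset\del Y_i$. Suppose that every component of $F_i$, and of the closure of $\del Y_i-F_i$, has negative Euler characteristic. Then the gluing surface is incompressible, and each component of the result is simple, or closed and hyperbolic.
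\end{lemma}

\begin{proof}
See \cite[Lemma 2.5]{My1} or \cite[Lemma 2.1]{My2} for incompressibility and the absence of essential spheres, disks, annuli and tori. A closed component is then Haken and atoroidal. It is not Seifert fibered, since its group contains that of a simple manifold. So it is hyperbolic by \cite{Th1}.
\end{proof}

\head{Mazur cobordisms}

\begin{defn}
A \emph{Mazur cobordism} $W$ on a $3$-manifold $Y$ is obtained by attaching equal numbers of $1$- and $2$-handles to the interior of the top of $Y\times I$. The attaching link of the $2$-handles must be \emph{homotopic} to a link that would cancel the $1$-handles geometrically. The top $Y^*$ of $W$ is called a \emph{replacement} of $Y$. Note that $\del Y^*=\del Y$.
\end{defn}

A finite cover of a Mazur cobordism is again one, since the homotopy lifts. The next lemma is Mazur's argument \cite{Maz}.

\begin{lemma}\label{L:mazur}
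A Mazur cobordism $W$ deformation retracts to $Y$. The inclusion of $Y^*$ induces an isomorphism on homology with coefficients in any $\bz[\pi_1(Y)]$-module. The double $W\cup_{Y^*}-W$ is diffeomorphic to $Y\times I$ relative to its boundary.
\end{lemma}

\begin{proof}
The homotopy type of $W$ relative to $Y$ depends only on the homotopy classes of the attaching maps. This gives the first claim, and the second follows by Poincar\'e--Lefschetz duality.

For the third, consider $W\times[-1,1]$. Its $2$-handles are attached along a link in a $4$-manifold, where homotopy implies isotopy. Thus they cancel the $1$-handles, whatever the framings. We get a diffeomorphism $W\times[-1,1]\cong Y\times I\times[-1,1]$ that is the identity on $(Y\times0\cup\del Y\times I)\times[-1,1]$. The remaining parts of the two boundaries are $W\cup_{Y^*}-W$ and a copy of $Y\times I$.
\end{proof}

The following use of Myers' work is also known; compare \cite[Remark 1.7]{IPT}.

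\begin{lemma}\label{L:replace}
If $Y$ is connected and has nonempty boundary with all components of genus at least $2$, then $Y$ has a simple replacement.
\end{lemma}

\begin{proof}
Attach one $1$-handle. By \cite[Theorem 1.1]{My2}, the knot $S^1\times\mathrm{pt}$ in $Y\#(S^1\times S^2)$ is homotopic to a knot whose exterior is irreducible and has no essential disks, annuli or tori. The double of this exterior along $\del Y$ is hyperbolic with two cusps. Attach a $2$-handle along the knot with a large framing. The double of $Y^*$ is hyperbolic by Thurston's Dehn surgery theorem, and so $Y^*$ is simple.
\end{proof}

\head{Kleinian groups}

We say that an isometry $g$ \emph{moves} $x\in\HH$ by $d(x,gx)$. The convex hull of the limit set of a group $H$ is written $\CH(H)$.

\begin{lemma}\label{L:compact}
Let $Y$ be simple, and fix a finite generating set for $\pi_1(Y)$. The following hold with constants independent of the choice of discrete faithful action of $\pi_1(Y)$ on $\HH$.
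\begin{enumerate}
\item[\bf a)] Some point is moved a bounded distance by all the generators.
\item[\bf b)] Given noncommuting $\alpha,\beta\in\pi_1(Y)$ and $C>0$, the set of points moved at most $C$ by both $\alpha$ and $\beta$ has bounded diameter.
\end{enumerate}
\end{lemma}

\begin{proof}
Thurston \cite{Th2} proved that the space of discrete faithful representations of $\pi_1(Y)$, modulo conjugacy, is compact. This gives a). If b) failed, there would be a convergent sequence of representations and a sequence of points, each moved at most $C$ by $\alpha$ and $\beta$, tending to infinity. In the limit, $\alpha$ and $\beta$ would share a fixed point at infinity. Two such elements of a torsion-free Kleinian group commute.
\end{proof}

\begin{lemma}\label{L:margulis}
For each $C$ there is $\mu(C)>0$ with the following property. Let $g$ and $a$ lie in a discrete group of isometries of $\HH$, with $g$ loxodromic. If some point $x$ is moved less than $\mu(C)$ by $g$ and at most $C$ by $a$, then $a$ preserves the axis of $g$.
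\end{lemma}

\begin{proof}
If $\mu(C)$ is small, then $g$ is close to a rotation about $x$. By compactness of $SO(3)$, some power $g^j$, with $j\geq1$ bounded in terms of $C$, moves the whole $C$-ball about $x$ by less than the Margulis constant. Then $g^j$ and $ag^ja^{-1}$ both move $x$ by less than that constant. They generate an elementary group, and so have the same axis.
\end{proof}

Now let $N=\HH/\Gamma$ be a closed manifold. Call $x\in\HH$ \emph{$C$-anchored} if two noncommuting elements of $\Gamma$ move it at most $C$. Stabilizers of axes in $\Gamma$ are cyclic. So by Lemma \ref{L:margulis}, every nontrivial element of $\Gamma$ moves a $C$-anchored point by at least $\mu(C)$. Points within distance $r$ of a $C$-anchored point are $(C+2r)$-anchored.

Let $Y\subset N$ be simple and $\pi_1$-injective, with group $\Gamma_Y\subset\Gamma$. Since $\Gamma_Y$ has infinite index and is not a surface group, it is convex cocompact, and its boundary subgroups are quasi-Fuchsian \cite{Bon,Can}. We call their convex hulls the \emph{walls} of $Y$.

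\begin{lemma}\label{L:walls}
If $g\in\Gamma-\Gamma_Y$, then every geodesic segment from $\CH(\Gamma_Y)$ to $g\CH(\Gamma_Y)$ meets a wall of $Y$.
\end{lemma}

\begin{proof}
The lift $\widetilde Y$ stabilized by $\Gamma_Y$ is separated from $g\widetilde Y$ by one of its boundary planes. The limit circle $\Lambda$ of this plane bounds closed disks $D_-$ and $D_+$ containing the limit sets of $\Gamma_Y$ and $g\Gamma_Yg^{-1}$ respectively. The convex hulls of $D_-$ and $D_+$ cover $\HH$, and their intersection is the convex hull of $\Lambda$. The segment starts in one and ends in the other.
\end{proof}

\head{Skinning maps and models}

By the Ahlfors--Bers theory, convex cocompact structures on a simple manifold $Y$ are parametrized by their conformal boundaries, which range over the Teichm\"uller space of $\del Y$. We use the Teichm\"uller metric, taking the maximum over components. Each boundary subgroup is quasi-Fuchsian, and so determines two conformal structures. The one \emph{facing away from $Y$} is the conformal boundary. The \emph{skinning map} $\sigma_Y$ sends the structures facing away from $Y$ to those \emph{facing into $Y$}. It commutes with lifting structures to finite covers of $Y$, since passing to a finite-index subgroup does not change the limit set.

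\begin{theorem}\label{T:skin}
Let $Y$ be simple.
\begin{enumerate}
\item[\bf a)] {\rm(Thurston; see \cite{Kent,LO})} The image of $\sigma_Y$ is bounded.
\item[\bf b)] {\rm(McMullen \cite{Mc1})} The map $\sigma_Y$ is $c$-Lipschitz for some $c=c(Y)<1$.
\end{enumerate}
\end{theorem}

We also need the following standard facts \cite[Chapter 2]{Mc2}. Two convex cocompact structures on $Y$ whose conformal boundaries are at distance at most $d$ are conjugate by a $K$-bilipschitz homeomorphism $\Phi$ of $\HH$. For each closed set $\Lambda$ at infinity, $\Phi$ takes the convex hull of $\Lambda$ to within Hausdorff distance $K$ of the convex hull of $\Phi(\Lambda)$. Here $K$ depends \emph{only on $d$}, and not on $Y$.

Finally, we use a special case of the main theorem of Brock, Minsky, Namazi and Souto \cite{BMNS}.

\begin{theorem}\label{T:model}
Fix finitely many simple manifolds with complete markings on their boundaries, and a number $B$. There are $D$ and $K$ with the following property. Glue copies of these pieces into a closed manifold, so that on each gluing surface the two markings are at distance more than $D$ in the curve complex, and at distance at most $B$ in the curve complex of every proper subsurface. Then the hyperbolic metric is $K$-bilipschitz to a model metric, by a homeomorphism in the correct isotopy class. The model consists of a fixed metric on each piece, together with a product region for each gluing surface, given by the universal curve over a Teichm\"uller geodesic joining the two markings.
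\end{theorem}

\section{Equivariant triangulations}

We need a triangulation whose edges have bounded degree. Cooper and Thurston \cite{CT} found much more restrictive triangulations of closed manifolds. We need a relative version, but have no need to bound the degrees of vertices, and a short direct argument suffices.

A \emph{triangulation} here is a regular cell structure whose cells are simplices; its barycentric subdivision is a simplicial complex. The \emph{degree} of an edge is the number of tetrahedra containing it.

\begin{lemma}\label{L:triang}
Let $Y$ be a $3$-manifold with a simplicial triangulation $\kappa$ of its boundary, let $\Lambda$ be a tame graph in its interior, and let $n\ge1$. Then the barycentric subdivision of $\kappa$ extends to a triangulation of $Y$ with all edge degrees at most $12$. Its $1$-skeleton contains $\Lambda$, and each edge or circle of $\Lambda$ is divided into at least $n$ edges.
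\end{lemma}

\begin{proof}
Extend $\kappa$ to any simplicial triangulation containing a sufficiently fine subdivision of $\Lambda$. Consider its dual cells. Each edge $e$ has a dual polygon $D(e)$. Each vertex $v$ has a dual ball $D(v)$, which is the cone from $v$ on the union of the $D(e)$ with $v\in e$.

Retriangulate each $D(e)$, without changing its boundary, by a zigzag of diagonals. Each vertex then lies in at most three triangles of $D(e)$. If $e$ is an interior edge, also divide one triangle into three, and place the new vertex at the point $e\cap D(e)$. Now triangulate each $D(v)$ by coning from $v$. The result contains $\Lambda$, and restricts to the barycentric subdivision of $\kappa$.

An edge lying in some $D(e)$ belongs to at most three balls $D(v)$, and so has degree at most $6$. Every other edge joins some $v$ to a vertex $x$ in the base of its cone. At most three polygons of that base contain $x$, and each has at most four triangles at $x$. So the degree is at most $12$.
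\end{proof}

Fix once and for all a closed surface $\Sigma$ of genus $3$, a simplicial triangulation $\kappa$ of $\Sigma$, and a triangulation of $\Sigma\times I$ that restricts to the barycentric subdivision of $\kappa$ at both ends. The construction depends on three parameters: integers $m\ge2$ and $n\ge1$, and a finite characteristic cover $X\to\Sigma$ of degree greater than one.

The quotient $M/G$ is a $3$-manifold, and the image of the singular set is a union of circles and trivalent graphs, the \emph{branch locus} (see \cite[\S3]{AKMR}). Put $J=[-m-2,m+2]$. Choose two disjoint balls in $M/G$ missing the branch locus. Embed $\Sigma\times J$ in one and $X\times J$ in the other.

Triangulate the $m$ \emph{slabs} $\Sigma\times[j+1,j+2]$, for $1\le j\le m$, as copies of $\Sigma\times I$. Triangulate the part with $t\le-2$ as their mirror image under $t\mapsto-t$, where $t$ is the coordinate on $J$. Lift these triangulations to $X\times J$. Extend over the complement of the two products by Lemma \ref{L:triang}, taking $\Lambda$ to be the branch locus. The parts of the products with $|t|<2$ are left untriangulated.

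Let $Y\subset M$ be the preimage of the triangulated region, and let $\calt$ be the second barycentric subdivision of the lifted triangulation. A barycentric subdivision changes a degree bound $d$ to at most $\max(2d,6)$. Thus we have proved:

\begin{proposition}\label{P:triang}
There is a universal $d$ such that the $G$-invariant triangulation $\calt$ has these properties.
\begin{enumerate}
\item[\bf a)] $G$ permutes the triangles and tetrahedra freely. The singular set lies in the $1$-skeleton and in the interior of $Y$.
\item[\bf b)] An edge whose stabilizer has order $p$ has degree at most $pd$.
\item[\bf c)] Every circle in the singular set contains at least $n$ edges.
\end{enumerate}
\end{proposition}

\section{Replacement bricks and necks}

\head{Bricks}

Choose a side of each triangle of $\calt$, invariantly under $G$. Drill a small unknotted tunnel, with both ends on the triangle, out of the tetrahedron on that side. Add the tunnel as a $1$-handle to the region on the other side. For triangles in the levels $|t|=2,\dots,m+2$, choose the side of larger $|t|$. Inside the slabs, use a choice fixed once on $\Sigma\times I$.

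Each triangle becomes a one-holed torus $F$, called a \emph{face}. The meridian and longitude of the tunnel give free generators $\alpha_F,\beta_F$ of $\pi_1(F)$. Each tetrahedron becomes a handlebody of genus $4$, called a \emph{brick}, whose boundary is the union of four faces.

The vertices of a tetrahedron in a barycentric subdivision are canonically ordered, and we make the tunnels standard in the resulting coordinates. Each brick, with its faces and their generators, is then identified with one of finitely many models. Fix a simple replacement of each model by Lemma \ref{L:replace}, and use it in every brick of that type. From now on, ``brick'' means the replaced brick.

\begin{proposition}\label{P:bricks}
The bricks of a component of $Y$, of a single slab, or of a component of the complement of the products in $M$, form a simple manifold. It is assembled from them by successive applications of Lemma \ref{L:glue}.
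\end{proposition}

\begin{proof}
In each case the triangulation is the barycentric subdivision of a simplicial complex. Its tetrahedra are therefore grouped into dual balls $D(v)$, each a cone on a triangulated sphere or disk.

Triangulated $2$-spheres and disks are shellable. So $D(v)$ can be built one tetrahedron at a time, each meeting the union of its predecessors in a disk made of triangles. After that, add the balls $D(v)$ one at a time. Any union of dual balls is a manifold, and each ball meets the earlier ones in a subsurface of its boundary, again made of triangles.

At each step, consider a component of the gluing surface, or of its complement in either boundary. It is made of $f\ge1$ triangles, and $f\ge4$ if it is closed. Adding the tunnels lowers its Euler characteristic by $2f$, which makes it negative. So Lemma \ref{L:glue} applies.
\end{proof}

Let $T$ be the simple manifold formed by the bricks of one slab over $\Sigma$. Both of its boundary components are copies of the surface $\Sigma^+$ obtained by adding the tunnels to $\Sigma$. Each original brick lies in a ball, and so lifts to $X\times J$. The bricks of a slab over $X$ therefore form a finite cover $T_X$ of $T$.

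\head{Necks}

Fix a pseudo-Anosov map $\psi$ of $\Sigma$ such that no nontrivial finite-order element of the extended mapping class group commutes with a nonzero power of $\psi$. Such maps exist because this group has no nontrivial finite normal subgroup in genus $3$; see \cite[\S6.2]{DGO}.

Fix simple replacements $U$ of $\Sigma\times[1,2]$, with the tunnels added to its top, and $V$ of $\Sigma\times[-1,1]$. Use $U$ in $\Sigma\times[1,2]$ and its mirror image $\overline U$ in $\Sigma\times[-2,-1]$. In $\Sigma\times[-1,1]$, use the Mazur cobordism for $V$ transported by $\psi^k\times\mathrm{id}$. The result is a replacement
\[
P_k=\overline U\cup_{\psi^{k}}V\cup_{\psi^{-k}}U
\]
of the middle of $\Sigma\times J$, and it is simple by Lemma \ref{L:glue}. Its Mazur cobordism gives a surjection $q\colon\pi_1(P_k)\to\pi_1(\Sigma)$.

Let $P_{k,X}$ be the cover corresponding to $q^{-1}(\pi_1X)$. It is a replacement of the middle of $X\times J$. We call $P_{k,X}$ a \emph{neck of type $X$}, and $P_k$ a neck of type $\Sigma$. The two surfaces along which the middle piece is glued are the \emph{fibers} of the neck.

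\begin{lemma}\label{L:neck}
There are universal $k_0$ and $C$ such that the following hold for $k\ge k_0$, in the hyperbolic metrics with geodesic boundary.
\begin{enumerate}
\item[\bf a)] Closed geodesics in $P_k$ have length at least $1/C$, and $k/C\le\vol(P_k)\le Ck$. Each boundary point is the base of two noncommuting loops of length at most $C$ that lie in $\ker q$.
\item[\bf b)] Given $r$, there are covers $X$ of arbitrarily large degree with this property: the points of $P_{k,X}$ that lie within $r$ of the boundary, or on an essential loop of length at most $r$, have total volume bounded independently of $k$.
\item[\bf c)] For each type $X$, including $\Sigma$, there is $C_X$ such that the loops of length at most $C_X$ at any point of $P_{k,X}$ generate a group containing the group of a fiber. For each fiber there is a point, at distance at least $k/C$ from the boundary, where the loops of length at most $r$ generate exactly its group whenever $C_X\le r\le k/C$.
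\end{enumerate}
\end{lemma}

\begin{proof}
The double of $P_k$ is glued from two copies of $U\cup_{\Sigma^+}\overline U$ and two copies of $V$, by the maps $\psi^{\pm k}$. For fixed markings, the curve complex distances tend to infinity with $k$, while the proper subsurface distances stay bounded \cite{Mi2}. So Theorem \ref{T:model} applies.

The Teichm\"uller geodesics in the model stay a bounded distance from the axis of $\psi$ \cite{Mi1}. We may therefore take each product region to be $\Sigma\times[0,k]$, with a metric lifted from a fixed metric on the mapping torus of $\psi$. We also make the model symmetric under the doubling reflection.

In the universal cover, the bilipschitz map conjugates each lift of this reflection to a map with the same boundary values as a hyperbolic reflection. These two maps are a uniformly bounded distance apart, and hence so are their mirrors. It thus suffices to check the assertions in the model of $P_k$.

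The model is built from finitely many compact Riemannian pieces, about $2k$ in all. This gives the bounds on lengths and volume in a). The loops $\alpha_F,\beta_F$ of a face of $\Sigma^+$ are null-homotopic in $\Sigma\times J$. They give the required loops in $\ker q$.

For b), consider essential loops of length at most a given constant, based in a product region and too far from its ends to leave it. Up to powers of $\psi$ and conjugacy, their images under $q$ lie in a finite set of nontrivial elements that is independent of $k$. By residual finiteness, there are characteristic subgroups of arbitrarily large finite index that miss this set. None of these loops lifts to the corresponding cover. The remaining points lie within a bounded distance of the fixed pieces, and have bounded volume.

For c), every point of the model is a bounded distance from a level surface of a product region, and the level surfaces have bounded geometry. For the second assertion, take a point on the middle level.
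\end{proof}

\section{Gluing the replacements and the proof of Theorem A}

We restate the main result.

\begin{thmA}
There is a universal $\eps_0>0$ such that, for any action of a finite group $G$ on a closed connected $3$-manifold $M$ and any $R,\delta>0$, there is an equivariant invertible $\bz[\pi_1(M)]$-homology cobordism from $M$ to a hyperbolic manifold $N$ with {\rm a)} $\inj(N)\ge\eps_0$, {\rm b)} $\vol(N_{<R})<\delta\vol(N)$, and {\rm c)} $\Isom(N)=G$. The cobordism is a product near the singular set, deformation retracts to $M$, and has its mirror image as an inverse.
\end{thmA}

The parameters will be chosen in this order: $n$ depending on $|G|$, then $X$ depending on $R$, $\delta$ and $|G|$, then $m$ depending on $X$, then the triangulation, and finally $k$.

\head{The cobordism}

Let $N$ be obtained from $M$ by making all the replacements of \S4. It is the union of the bricks, $|G|$ necks of type $X$, and $|G|$ necks of type $\Sigma$. After shrinking them slightly, the replaced regions are disjoint smooth submanifolds of $M$. They miss the singular set and are permuted freely by $G$.

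Glue their Mazur cobordisms equivariantly to the product cobordism on the rest of $M$. This gives a Mazur cobordism from $M$ to $N$, and Lemma \ref{L:mazur} supplies all the stated properties of the cobordism. The trivialization of the double is equivariant, because it can be made in one region from each orbit and then translated.

By Proposition \ref{P:bricks} and Lemma \ref{L:glue}, $N$ is hyperbolic, and the bricks, slabs and necks are $\pi_1$-injective. By \cite{DL} we may choose the hyperbolic metric to be $G$-invariant. Write $N=\HH/\Gamma$, and let $\Gamma'$ be the discrete group of all lifts of elements of $G$.

\begin{lemma}\label{L:distinct}
The groups of distinct bricks are not conjugate in $\Gamma$.
\end{lemma}

\begin{proof}
A brick group embeds in no surface group. So at each gluing step it fixes a unique vertex of the Bass--Serre tree. Two brick groups that are conjugate after the step were therefore already conjugate in a single component before it. The lemma follows by induction.
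\end{proof}

\head{The geometry of the necks}

The next proposition removes the dependence on genus.

\begin{proposition}\label{P:necks}
There is a universal $K\geq 1$ with the following property. For each type $X$, including $\Sigma$, there is $m_X$ such that if $m\ge m_X$ and $k\ge k_0$, then the group $\Gamma_P$ of any neck $P\subset N$ of type $X$ is conjugate to the group of the metric with geodesic boundary on $P_{k,X}$ by a $K$-bilipschitz map $\Phi$ of $\HH$. This map matches their convex hulls, and their walls, to within Hausdorff distance $K$.
\end{proposition}

\begin{proof}
Let $S_0=\del P$, and let $S_1,\dots,S_m$ be the successive boundaries between layers as one moves out through the slabs. Each $S_j$ has two components, both of which cover $\Sigma^+$. A copy of $T_X$, or of its mirror image, lies between corresponding components of $S_{j-1}$ and $S_j$.

The two quasi-Fuchsian groups of $S_j$ determine four conformal structures. Let $\Delta_j$ be the greatest distance from one of these to the set of structures lifted from $\Sigma^+$. The skinning maps of $T_X$ and $P$ both take lifted structures to lifted structures. By Theorem \ref{T:skin}b, the first is $c$-Lipschitz for some $c=c(T_X)<1$, and the second is $1$-Lipschitz for every $k$.

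For $1\le j\le m-1$, every structure on $S_j$ faces into a slab, and so is a value of its skinning map. Hence
\[
\Delta_j\le c\max(\Delta_{j-1},\Delta_j,\Delta_{j+1}).
\]
The structures on $S_0$ that face into slabs are within $c\max(\Delta_0,\Delta_1)$ of lifted ones. The other two are their image under $\sigma_P$, so $\Delta_0\le c\max(\Delta_0,\Delta_1)$. By induction, $\Delta_j\le c\Delta_{j+1}$ for $0\le j\le m-1$.

By Theorem \ref{T:skin}a applied to $T_X$, the number $\Delta_{m-1}$ is bounded in terms of $X$ alone. We can therefore choose $m_X$ so that $\Delta_0\le\Delta_1\le1$ whenever $m\ge m_X$.

Each component of the conformal boundary of $\Gamma_P$ is thus a component of $\sigma_{T_X}(y)$, for some $y$ within distance $1$ of a lifted structure. So it lies within distance $1$ of the lift of a point of a fixed bounded set, the image of $\sigma_T$.

On the other hand, in the metric with geodesic boundary on $P_k$, the two structures on each boundary component are mirror images. The one facing into $P_k$ is a value of $\sigma_U$, and so lies in a bounded set independent of $k$. Lifting to a cover does not increase Teichm\"uller distance. The conformal boundaries of the two groups in the statement are therefore a universally bounded distance apart. The facts recalled after Theorem \ref{T:skin} finish the proof.
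\end{proof}

From now on, $k\ge k_0$ and $m\ge\max(m_X,m_\Sigma)$.

\begin{lemma}\label{L:neckthick}
There is a universal $\eps_1>0$ such that, for each neck $P$, every nontrivial element of $\Gamma$ moves every point of $\CH(\Gamma_P)$ by at least $\eps_1$.
\end{lemma}

\begin{proof}
Suppose that $g\ne1$ moves $x\in\CH(\Gamma_P)$ by less than $1$. If $g\in\Gamma_P$, its translation length is at least $1/(KC)$, by Lemma \ref{L:neck}a and Proposition \ref{P:necks}.

Otherwise, Lemma \ref{L:walls} puts $x$ within distance $1$ of a wall. Then $\Phi^{-1}(x)$ is a universally bounded distance from a boundary plane. The loops in $\ker q$ from Lemma \ref{L:neck}a lift to every neck. So $x$ is $C'$-anchored for a universal $C'$, and $g$ moves it by at least $\mu(C')$.
\end{proof}

\head{Straightening the bricks}

Let $Y^*\subset N$ be the union of the bricks. In each model brick, fix a base point, a finite presentation of the fundamental group, and an arc from the base point to a base point in each face. We use these to define a $2$-complex $Z_Y$ with a map to $Y^*$.

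The vertices of $Z_Y$ are the base points of the bricks and faces. Its edges are the generators of the brick groups, the loops $\alpha_F$ and $\beta_F$, and the arcs from bricks to faces. For each edge of $\calt$ in $\del Y$, add one more edge: an arc in $\del Y^*$ that crosses it and joins the base points of the two adjacent faces.

There are three kinds of $2$-cells. The first are the relators of the brick groups. The second express $\alpha_F$ and $\beta_F$ in the generators of each brick containing $F$. The third kind has one cell for each edge $e$ of $\calt$, attached along the \emph{circuit} of $e$. This is an edge path representing a small loop around $e$. It passes through the base point of each brick containing $e$, and is closed up by the crossing arc if $e\subset\del Y$. Its passage through a brick is a fixed word, depending only on the model and on which of its edges is $e$.

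Removing a neighborhood of the $1$-skeleton of $\calt$ from $Y^*$ leaves the bricks glued along disjoint faces. Restoring it adds one relation for each interior edge. So by van Kampen's theorem, $Z_Y\to Y^*$ is an isomorphism on $\pi_1$ for each component. The loops and crossing arcs of the boundary faces form a graph $Z_\del\subset Z_Y$, which surjects onto the group of each component of $\del Y^*$.

Lift $Z_Y$ to the universal cover of $N$. The group $\Gamma'$ acts freely on the lifted vertices, so we can reposition them equivariantly as follows. Send a lifted base point of a brick to a point moved a bounded distance by the corresponding generators, using Lemma \ref{L:compact}a. Call this point a \emph{center} of the brick. Send a lifted base point of a face $F$ to the nearest point of $\CH(\pi_1F)$ to the center of an adjacent brick. Map edges to geodesic segments, and map each $2$-cell into the convex hull of its vertices.

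\begin{lemma}\label{L:straight}
There is a universal $C_1$ such that every edge of this straightened complex has length at most $C_1$, and every vertex is $C_1$-anchored. The lifts of $Z_\del$ map into walls of the necks.
\end{lemma}

\begin{proof}
There are finitely many models, so the generators of the brick groups have bounded length. The noncommuting elements $\alpha_F,\beta_F$ are bounded words in these generators, and so move the center of each adjacent brick a bounded distance.

Nearest point projection to $\CH(\pi_1F)$ is equivariant and $1$-Lipschitz. So $\alpha_F$ and $\beta_F$ also move the new base point of $F$ a bounded distance. By Lemma \ref{L:compact}b, this point is a bounded distance from the adjacent centers. A crossing arc is homotopic to the rest of its circuit, which has bounded length by Proposition \ref{P:triang}b. Finally, walls are convex, and each contains the convex hulls of its face groups.
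\end{proof}

\head{The lower bound on the injectivity radius}

We first show that only axes of rotations can be short.

\begin{proposition}\label{P:short}
There is a universal $\eps_2\in(0,1)$ such that any primitive closed geodesic $\gamma\subset N$ of length less than $\eps_2$ is embedded and is a circle in the singular set.
\end{proposition}

\begin{proof}
For $\eps_2$ below the Margulis constant, $\gamma$ is embedded. Suppose that it is not contained in the singular set. We claim that the straightened complex misses $\gamma$, provided $\eps_2$ is less than a universal constant.

Every $2$-cell has bounded perimeter, except perhaps those of edges whose stabilizers have order $p\ge3$. A cell of bounded perimeter consists of points that are anchored with a universal constant, by Lemma \ref{L:straight}. So it misses $\gamma$.

Now consider the lifted circuit of an edge with $p\ge3$. It is invariant under a rotation $\rho\in\Gamma'$ of order $p$ that shifts it by $1/p$ of its length. By Proposition \ref{P:triang}b, $\rho$ moves each vertex of the circuit by at most a universal constant $C_2$. Displacement functions are convex, so the same bound holds on the whole cell. Suppose that a lift $\widetilde\gamma$ meets the cell, and that $\eps_2<\mu(C_2)$. By Lemma \ref{L:margulis}, $\rho$ preserves $\widetilde\gamma$. Since $\rho$ is not a half-turn, $\widetilde\gamma$ is its axis. This is contrary to assumption, and proves the claim.

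Form a complex $Z$ by attaching the necks to $Z_Y$ along the mapping cylinder of $Z_\del\to\del Y^*$. By van Kampen's theorem, the natural map $Z\to N$ is an isomorphism on $\pi_1$.

For each neck $P$, the convex core $\CH(\Gamma_P)/\Gamma_P$ is aspherical with group $\Gamma_P$, and the adjacent part of $Z_\del$ already maps into it. So the straightened map extends to all of $Z$, in the natural homotopy class, with each neck and its mapping cylinder going into the corresponding core. If $\eps_2<\eps_1$, the images of these cores miss $\gamma$ by Lemma \ref{L:neckthick}.

The identity of $\pi_1(N)$ therefore factors through $\pi_1(N-\gamma)$. Since $N$ is irreducible and $\gamma$ is essential, $N-\gamma$ is irreducible. It is thus an open aspherical $3$-manifold, and the third homology of its group is zero. But $H_3(\pi_1N)=\bz$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem {\rm A\,a)}]
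We show that if $n$ is large in terms of $|G|$, there is no geodesic $\gamma$ as in Proposition \ref{P:short}. Then $\eps_0=\eps_2/2$ works.

Such a $\gamma$ contains at least $n$ edges of $\calt$. So at least $n/6$ distinct bricks have an edge on $\gamma$. Fix a lift $\widetilde\gamma$. As in the last proof, each of these bricks has a center that is moved a universally bounded distance by a nontrivial rotation about $\widetilde\gamma$ of order at most $|G|$. The distance from this center to $\widetilde\gamma$ is therefore bounded in terms of $|G|$.

Since $\gamma$ has length less than $1$, we can translate these centers along $\widetilde\gamma$ into a single ball, whose radius depends only on $|G|$. Let $o$ be one of them. The generators of all the corresponding brick groups move $o$ at most a distance $r$ depending only on $|G|$.

The point $o$ is $C_1$-anchored, so its $\Gamma$-orbit is $\mu(C_1)$-separated. By comparing volumes, the number of elements of $\Gamma$ that move $o$ at most $r$ is bounded by some $n_1=n_1(|G|)$. Subsets of these elements generate at most $2^{n_1}$ subgroups. Lemma \ref{L:distinct} now gives $n/6\le2^{n_1}$. So it suffices to choose $n>6\cdot2^{n_1}$.
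\end{proof}

\head{The volume of the thin part}

For the rest of the proof, all the choices except $k$ are held fixed. In particular $Y^*$ does not vary.

\begin{lemma}\label{L:cover}
There is $C_3$, independent of $k$, such that every point of $N$ lies in the image of the convex core of a neck or within $C_3$ of the image of a center of a brick.
\end{lemma}

\begin{proof}
Fix a triangulation of $Y^*$. Slide each vertex along a fixed path to the base point of a face, staying in $\del Y^*$ if the vertex lies there. Then send it to the repositioned base point, and straighten all the simplices.

Each edge is homotopic to a fixed edge path in $Z_Y$. By Lemma \ref{L:straight}, its image has length bounded independently of $k$. The boundary maps into walls, so the map extends over each neck into its core. The resulting map $N\to N$ is homotopic to the identity, and hence is onto.
\end{proof}

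\begin{proof}[Proof of Theorem {\rm A\,b)}]
Put $r=2KR+2K^2+K$, and choose $X$ as in Lemma \ref{L:neck}b. Below, $O(1)$ denotes a quantity bounded independently of $k$. We estimate the volume of $N_{<R}$ in each of the regions given by Lemma \ref{L:cover}.

The neighborhoods of the centers have volume $O(1)$. The cores of the necks of type $\Sigma$ have total volume at most $|G|K^3Ck+O(1)$, by Lemma \ref{L:neck}a and Proposition \ref{P:necks}.

Now let $P$ be a neck of type $X$, and let $x$ be a point of its core that maps into $N_{<R}$. By Lemma \ref{L:walls}, either $x$ is within $2R$ of a wall, or it lies on an essential loop in $\HH/\Gamma_P$ of length less than $2R$. So $\Phi^{-1}(x)$ lies either in the set described in Lemma \ref{L:neck}b, or outside $P_{k,X}$ and within $K^2$ of its boundary. Both sets have volume $O(1)$. Altogether,
\[
\vol(N_{<R})\le|G|K^3Ck+O(1).
\]

For a lower bound on $\vol(N)$, consider the points of $P_{k,X}$ at distance more than $r$ from the boundary. The map $\Phi$ sends them into the core of $P$ and off the walls. By Lemma \ref{L:walls}, this part of the core embeds in $N$. If $\nu$ is the degree of $X\to\Sigma$, it follows that
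\[
\vol(N)\ge K^{-3}\nu k/C-O(1).
\]
Hence $\limsup_{k\to\infty}\vol(N_{<R})/\vol(N)\le|G|K^6C^2/\nu$. The constants $K$ and $C$ are universal, so we may choose $X$ to make this less than $\delta$. Then b) holds for all large $k$.
\end{proof}

\head{Isometries}

\begin{proof}[Proof of Theorem {\rm A\,c)}]
Let $\Gamma(x,r)$ be the subgroup of $\Gamma$ generated by the elements that move $x$ at most $r$. By Lemma \ref{L:cover}, Lemma \ref{L:neck}c and Proposition \ref{P:necks}, there is $r_0$, independent of $k$, such that every $\Gamma(x,r_0)$ contains a conjugate of a brick group or of a fiber group. Take $r_0\geq K\max(C_X,C_\Sigma)$. For large $k$, each fiber group equals $\Gamma(x,r_0)$ for some $x$. Indeed, take the image under $\Phi$ of the point in Lemma \ref{L:neck}c, and use Lemma \ref{L:walls} to exclude elements outside the group of the neck.

Let $h$ be an isometry of $N$, possibly reversing orientation, and let $\tilde h$ be a lift. It conjugates a fiber group $\Gamma(x,r_0)$ to $\Gamma(\tilde hx,r_0)$. The latter is a closed surface group, so it contains no brick group. It therefore contains a conjugate of a fiber group, necessarily with finite index. Fiber groups are malnormal, since both sides of a fiber are simple. So this index is one.

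Thus $h$ permutes the homotopy classes of the fibers. The fibers are disjoint, incompressible and pairwise nonparallel, so $h$ is isotopic to a homeomorphism preserving their union \cite{Wal}. Exactly one complementary region has boundary components of two different genera, and this region must be preserved. The group $G$ acts transitively on its boundary components of genus $3$. After composing $h$ with an element of $G$, we may assume that it preserves one such fiber $F\cong\Sigma$, and each side of $F$.

Some lift $\tilde h$ now normalizes the quasi-Fuchsian group $\pi_1(F)$ and preserves both components of its domain of discontinuity. The induced extended mapping class $f$ fixes both conformal structures of this group. One of these is a value of $\sigma_U$, and the other is a value of $\sigma_V$ transported by $\psi^k$. By Theorem \ref{T:skin}a, they lie in $\mathcal B$ and $\psi^k\mathcal B$ respectively, for a compact set $\mathcal B$ independent of $k$.

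So $f$ and $\psi^{-k}f\psi^k$ both belong to the finite set of extended mapping classes that have a fixed point in $\mathcal B$. Suppose that some $f\ne1$ had this property for infinitely many $k$. Two of these conjugates would coincide, and the finite-order element $f$ would commute with a nonzero power of $\psi$. This contradicts the choice of $\psi$.

Hence $f=1$ for large $k$. After adjusting $\tilde h$ by an element of $\pi_1(F)$, it centralizes $\pi_1(F)$. It then fixes the limit circle pointwise and preserves its sides, and so is the identity. Thus the original isometry lies in $G$. This completes the proof of Theorem A.
\end{proof}

\section{Applications of hyperbolization}

\head{Analytic torsion}

\begin{proof}[Proof of Corollary \ref{C:spheres}]
Apply Theorem A to a representative of the class, with $G$ trivial, $R=i$ and $\delta=1/i$. The resulting manifolds $N_i$ are homology spheres in that class. They are uniformly discrete by a), and converge to $\HH$ by b). They contain embedded balls of unbounded radius, so $\vol(N_i)\to\infty$.

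For an integer homology sphere, the Cheeger--M\"uller formula reduces to $\tau(N_i)=-\log\vol(N_i)$; see \cite[\S1]{BD}. Hence $\tau(N_i)/\vol(N_i)\to0$.
\end{proof}

Starting instead from a connected sum of lens spaces and copies of $S^1\times S^2$, one obtains such a sequence with any prescribed finitely generated first homology group, and with the same bound $\eps_0$.

\head{Finite groups acting on homology spheres}

\begin{proof}[Proof of Corollary \ref{C:groups}]
Apply Theorem A to the given action, with $R=i$ and $\delta=1/i$. Part c) identifies the isometry group. The replacements are made in the free part of the action, so nothing changes near the singular set.
\end{proof}

\head{Equivariant corks}

A \emph{$G$-cork} in a closed $4$-manifold $Q$ is a compact contractible submanifold $A\subset Q$ with a $G$-action on $\del A$, such that removing $A$ and regluing it by distinct elements of $G$ gives distinct smooth manifolds. The following deduction is the one in \cite{AKMR}, applied to the new cobordism.

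\begin{proof}[Proof of Corollary \ref{C:corks}]
By \cite{AKMR0}, there is a $G$-cork $A\subset Q$. Let $W$ be the cobordism that Theorem A provides for $\del A$, and put $A'=A\cup W$. This is contractible, since $W$ deformation retracts to $\del A$. Its boundary satisfies a), b) and c).

The equivariant trivialization of $W\cup-W$ identifies $A$ with $A'\cup-W$, and so embeds $A'$ in $Q$. Each $g\in G$ extends over $-W$. Regluing $A'$ by $g$ therefore gives the same manifold as regluing $A$ by $g$, and so $A'$ is a $G$-cork.
\end{proof}

\end{document}
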